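\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lthm}{Theorem}
\renewcommand{\thelthm}{\Alph{lthm}}
\newtheorem{corl}[lthm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\Nm}{\mathbf{N}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\lle}{\preccurlyeq}
\DeclareMathOperator{\Gal}{Gal}
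\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Fitt}{Fitt}
\DeclareMathOperator{\Kl}{Kl}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rank}{rank}

\begin{document}

\title[Almost all two-dimensional Artin twists have rank zero]{Almost all odd two-dimensional Artin twists of an elliptic curve have rank zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E/\QQ$ be an elliptic curve and let $\rho$ run through the odd irreducible two-dimensional Artin representations of $G_\QQ$, ordered by conductor. We prove that $L(E,\rho,1)\ne0$ for $100\%$ of these representations. We deduce that, among those of conductor prime to that of $E$, the rank part of the Birch and Swinnerton-Dyer conjecture holds for $100\%$ and the average rank is zero. The main step shows that $L(E,\rho,1)\neq0$ for every $\rho$ of large conductor $N_\rho$ whose character field has degree at least $N_\rho^{3/4+\varepsilon}$.

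For a fixed prime $p$, we also verify the non-vanishing hypothesis underlying the cyclotomic Iwasawa theory of $E\otimes\rho$, with $O(X^{13/7+\varepsilon})$ exceptions among the $\gg X^2$ representations of conductor at most $X$ and prime to $p$. Outside this exceptional set, the hypothesis can be removed from the known results on Mazur's cotorsion conjecture and from the Mazur--Tate type theorems of Cauchi and Lei. The analytic results hold for all newforms of even weight.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Non-vanishing and the Iwasawa theory of elliptic curves}
Let $E/\QQ$ be an elliptic curve of conductor $N_E$ and let $p\nmid N_E$ be an odd prime. Write $\QQ_\infty=\bigcup_n\QQ_n$ for the cyclotomic $\ZZ_p$-extension of $\QQ$ and $\Gamma$ for its Galois group. An Euler system bounds a Selmer group only once it is known to be non-trivial. For $E$ itself, this is guaranteed by Rohrlich's theorem \cite{Ro84} that $L(E,\theta,1)\neq0$ for all but finitely many finite order characters $\theta$ of $\Gamma$. Kato \cite{Kato} combined it with his Euler system to prove Mazur's conjecture that the Selmer group of $E$ over $\QQ_\infty$ is cotorsion when $p$ is ordinary.

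Now let $\rho:G_\QQ\to\GL_2(\CC)$ be an odd irreducible Artin representation, with conductor $N_\rho$ and splitting field $F$, and let $r(E,\rho)$ be the multiplicity of $\rho$ in $E(F)\otimes\CC$. The Beilinson--Flach elements provide an Euler system for $E\otimes\rho$. Their first application was the following.

\begin{theorem}[{Bertolini--Darmon--Rotger \cite[Theorem A]{BDR}}]\label{thm:BDR}
If $(N_E,N_\rho)=1$ and $L(E,\rho,1)\neq0$, then $r(E,\rho)=0$.
\end{theorem}

However, the analogue of Rohrlich's theorem is open. The $L$-function has degree four, and its only critical point is the centre. Non-vanishing therefore appears as a hypothesis throughout the subject.

\subsection{The work of Cauchi and Lei}
Suppose that $E$ has no complex multiplication, and fix a prime above $p$ of the coefficient field of $\rho$. We call $(E,\rho,p)$ \emph{admissible} if it satisfies the conditions of \cite[\S6.3]{CL}:
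\begin{enumerate}
\item $(N_E,N_\rho)=1$;
\item $p\ge5$ and $p\nmid N_EN_\rho[F:\QQ]$;
\item $G_\QQ$ maps onto the automorphism group of $T_pE$;
\item the eigenvalues of $\rho(\mathrm{Frob}_p)$ are distinct modulo the fixed prime;
\item if $p$ is ordinary, neither eigenvalue is congruent to $a_p(E)^{\pm1}$;
\item if $p$ is supersingular, $a_p(E)=0$ and $4\nmid[F:\QQ]$.
\end{enumerate}
Let $\cX_n$ be the Pontryagin dual of the $\rho$-part of the $p$-primary Selmer group of $E$ over $F\QQ_n$. It is a module over the $p$-adic group ring $\Lambda_n$ of $\Gal(\QQ_n/\QQ)$. Cauchi and Lei constructed Theta elements $\Theta_n(E,\rho)$ and $\Theta^\pm_n(E,\rho)$ in $\Lambda_n$, which play the role of the modular elements of Mazur and Tate.

\begin{theorem}[{\cite[Theorem C]{CL}}]\label{thm:CL}
Let $(E,\rho,p)$ be admissible. Suppose that $L(E,\rho\otimes\theta,1)\neq0$ for a finite order character $\theta$ of $\Gamma$, of conductor $p^m$.
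\begin{itemize}
\item[(i)] If $p$ is ordinary, then $\cX_\infty$ is torsion over the Iwasawa algebra, and $\Theta_n(E,\rho)\in\Fitt_{\Lambda_n}\cX_n$ for all $n$.
\item[(ii)] Let $p$ be supersingular. If $m$ is even, then $\Theta^+_n(E,\rho)\in\Fitt_{\Lambda_n}\cX_n$ for all odd $n$. If $m$ is odd, then $\Theta^-_n(E,\rho)\in\Fitt_{\Lambda_n}\cX_n$ for all even $n$.
\end{itemize}
\end{theorem}

The torsion statement in (i) is Mazur's conjecture for $E\otimes\rho$. It is obtained in the course of the proof, from \cite[Theorem 11.6.4]{KLZ}.

The purpose of this article is to show that the non-vanishing hypotheses of Theorems \ref{thm:BDR} and \ref{thm:CL} hold for almost all $\rho$.

\subsection{Main theorems: central values}
Let $\cR$ be the set of isomorphism classes of odd irreducible two-dimensional Artin representations of $G_\QQ$, and let $\cR(X)$ consist of those with $N_\rho\le X$. Write $\QQ(\rho)$ for the field generated by the character of $\rho$. We fix a cuspidal newform $f$ of even weight $k\geq2$, of level $N_f$ and of arbitrary character. Complex multiplication is allowed.

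Our first result concerns individual representations.

\begin{lthm}\label{thmA}
Let $\varepsilon>0$. For all but finitely many $\rho\in\cR$ with
\[
[\QQ(\rho):\QQ]\ge N_\rho^{3/4+\varepsilon},
\]
we have $L(f,\rho,k/2)\neq0$.
\end{lthm}

There is no condition on the factorization of $N_\rho$, or on its common factors with $N_f$. We show that almost every $\rho$ has a large character field, which leads to the following.

\begin{lthm}\label{thmB}
We have $\#\cR(X)\gg X^2$. With at most
\[
O_f\left(X^2\exp\left(-(\log X)^{1/3}\right)\right)
\]
exceptions, every $\rho\in\cR(X)$ satisfies $L(f,\rho\otimes\theta,k/2)\neq0$ for all Dirichlet characters $\theta$ of conductor at most $X^{1/11}$. In particular, $L(f,\rho,k/2)\neq0$ for $100\%$ of $\rho\in\cR$.
\end{lthm}

\begin{remark}
The exponent $3/4$ in Theorem \ref{thmA} cannot be replaced by any number smaller than $1/2$. Let $K$ be an imaginary quadratic field in which all primes dividing $N_E$ split. For every large inert prime $\ell$, there is a ring class character of $K$ of conductor $\ell$ and order $\gg\ell$. Its induction $\rho$ has $[\QQ(\rho):\QQ]\gg N_\rho^{1/2-\varepsilon}$, and $L(E,\rho,1)=0$ because the root number is $-1$.
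\end{remark}

\subsection{Main theorems: the cyclotomic tower}
Theorem \ref{thm:CL} only asks for one non-zero value somewhere in the tower. For this we obtain a power saving by a second argument, which makes no use of the character field.

\begin{lthm}\label{thmC}
Let $p\nmid N_f$ be an odd prime and let $\varepsilon>0$. With at most $O_{f,p,\varepsilon}(X^{13/7+\varepsilon})$ exceptions, every $\rho\in\cR(X)$ with $p\nmid N_\rho$ has the following property. There are non-trivial finite order characters $\theta^+$ and $\theta^-$ of $\Gamma$, whose conductors are an even and an odd power of $p$ respectively, such that
\[
L(f,\rho\otimes\theta^+,k/2)\neq0\quad\text{and}\quad L(f,\rho\otimes\theta^-,k/2)\neq0.
\]
\end{lthm}

\subsection{Mordell--Weil groups and Selmer groups}
Let $\cR_E(X)$ be the set of $\rho\in\cR(X)$ with $(N_\rho,N_E)=1$.

\begin{corl}\label{corD}
Let $E/\QQ$ be any elliptic curve. Then
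\[
\frac1{\#\cR_E(X)}\sum_{\rho\in\cR_E(X)}\Big(r(E,\rho)+\ord_{s=1}L(E,\rho,s)\Big)\ll_E\exp\left(-\tfrac12(\log X)^{1/3}\right).
\]
Thus the average algebraic and analytic ranks are zero, and the equality $r(E,\rho)=\ord_{s=1}L(E,\rho,s)$ holds for $100\%$ of these $\rho$.
\end{corl}

\begin{corl}\label{corE}
Fix a curve $E/\QQ$ without complex multiplication and a prime $p$. With at most $O_{E,p,\varepsilon}(X^{13/7+\varepsilon})$ exceptions, the following hold for every $\rho\in\cR(X)$ such that $(E,\rho,p)$ is admissible.
\begin{itemize}
\item[(i)] If $p$ is ordinary, then $\cX_\infty$ is torsion, the multiplicity of $\rho$ in $E(F\QQ_n)\otimes\CC$, viewed as a representation of $\Gal(F\QQ_n/\QQ_n)$, is bounded, and $\Theta_n(E,\rho)\in\Fitt_{\Lambda_n}\cX_n$ for all $n$.
\item[(ii)] If $p$ is supersingular, then $\Fitt_{\Lambda_n}\cX_n$ contains $\Theta_n^+(E,\rho)$ for all odd $n$ and $\Theta_n^-(E,\rho)$ for all even $n$.
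\end{itemize}
Moreover, for $\rho$ outside the exceptional set of Theorem \ref{thmB}, assertion \textup{(i)} holds at every ordinary prime for which the triple is admissible.
\end{corl}

When $E$ and $p$ satisfy the conditions that concern them alone, there are $\gg X^2/\log X$ admissible $\rho$ (see Remark \ref{rk:admissible}). So the exceptions in Corollary \ref{corE} have density zero among them.

\begin{remark}
We do not prove the analogue of Rohrlich's theorem for every $\rho$. In particular, the representations of projective type $A_4$, $S_4$ or $A_5$ are only shown to be rare. They are placed in the exceptional sets, and we prove nothing about their $L$-values. Nor do we address the reverse inclusion of Fitting ideals.
\end{remark}

\subsection{Methods and earlier work}
The proof of Theorem \ref{thmA} rests on Rohrlich's method of averaging over Galois conjugates \cite{Ro84}, with the mollifier introduced into it by Chinta \cite{Chinta}. The closest earlier result is due to Pa\c sol and \c Turca\c s \cite[Theorem 5]{PT}, who proved non-vanishing for twists of $f$ by Dirichlet characters of large conductor $q$ and order above $q^{3/4+\varepsilon}$. Lemma \ref{lem:average} below, and the device of multiplying several short variables together in Lemma \ref{lem:sparse}, appear over $\QQ$ in \cite[\S3]{PT}. There the latter is attributed to Shekhar, Singh and Singh.

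We have to work over a quadratic field that varies with $\rho$. It may be real, and its discriminant may be a power of $N_\rho$. We therefore count ideals through the functional equations of Hecke $L$-functions, which is uniform in the field. The passage to the whole family $\cR$ uses the bounds of Michel and Venkatesh \cite{MV} for weight one forms, and those of Friedlander, Pomerance and Shparlinski \cite{FPS} for the Carmichael function. Counting Artin representations by conductor was studied by Rohrlich \cite{Ro13}. Theorem \ref{thmC} combines Rohrlich's average over the characters of $\Gamma$ with a large sieve in $\rho$.

For a fixed $\rho$, Ward \cite{Ward} studied twists of $p$-power conductor away from the centre. Radziwi\l\l\ and Yang \cite{RY} proved that every cusp form on $\GL_4$ over $\QQ$ has infinitely many Dirichlet twists with non-zero central value. Galois averages of class group and ring class twists are considered in \cite{VO}, and the non-vanishing of ray class $L$-functions in \cite{YZ}. We know of no earlier theorem on the density of non-vanishing in the family $\cR$.

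\section{Notation}

\subsection{Conventions}
We write $\tau$ for the divisor function. Implied constants may depend on $f$ and $\varepsilon$, and in \S\ref{sec:tower} on $p$. They never depend on $\rho$ or on a varying quadratic field. The notation $A\lle B$ means that $A\ll_\eta X^\eta B$ for every $\eta>0$.

If $V$ is a finite-image representation of a decomposition group $G$ at a prime $\ell$, its conductor exponent is
\begin{equation}\label{eq:cond}
a_\ell(V)=\int_{-1}^\infty\operatorname{codim}V^{G^u}\,du,
\end{equation}
where $G^u$ is the upper ramification filtration.

\subsection{Quadratic fields}
Let $K$ be a quadratic field, real or imaginary, of discriminant $D$. Its class number satisfies $h_K\ll|D|^{1/2}\log|D|$. It has at most $\tau(m)$ ideals of norm $m$, and an ideal $\fn$ has at most $\tau(\Nm\fn)^2$ divisors. Our Hecke characters have finite order, and their conductors are ideals. At most $4h_K\Nm\fq$ of them have conductor dividing $\fq$.

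We call $\rho\in\cR$ \emph{dihedral} if $\rho=\Ind_K^\QQ\psi$ for a Hecke character $\psi$ of some $K$. If $\fq$ is the conductor of $\psi$, then $N_\rho=|D|\Nm\fq$. Furthermore, $\det\rho$ is the product of the quadratic character of $K$ and the restriction of $\psi$ to the id\`eles of $\QQ$. We put
\[
\Psi_K(X)=\{\psi:\Ind_K^\QQ\psi\in\cR(X)\}.
\]
If $\rho$ is not dihedral, its projective image is $A_4$, $S_4$ or $A_5$, and we call it \emph{exotic}.

\subsection{Rankin--Selberg $L$-functions}
Every $\rho\in\cR$ is attached to a newform of weight one, level $N_\rho$ and character $\det\rho$, by the work of Hecke, Langlands, Tunnell and Khare--Wintenberger \cite{KW}. Let $M_\ell$ be the Weil--Deligne representation at $\ell$ of the unitary automorphic representation generated by $f$. Put
\[
\cL(s,\rho)=L\left(f,\rho,s+\tfrac{k-1}2\right)=\prod_\ell L(s,M_\ell\otimes\rho)=\sum_{m\ge1}a_\rho(m)m^{-s}.
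\]
The $M_\ell$ are tempered, so the inverse roots of all local factors have absolute value at most $1$. In particular $a_\rho(m)\ll_\eta m^\eta$.

By Rankin--Selberg theory \cite{Jac}, $\cL(s,\rho)$ is entire. It has a functional equation with gamma factor $(2\pi)^{-2s}\Gamma(s+\frac{k-1}2)^2$, conductor $C(\rho)\le(N_fN_\rho)^2$ and root number $W(\rho)$. Hence \cite[Theorem 5.3]{IK}, whenever $T_1T_2=C(\rho)$,
\begin{equation}\label{eq:AFE}
\cL(\tfrac12,\rho)=\sum_m\frac{a_\rho(m)}{\sqrt m}V\Big(\frac m{T_1}\Big)+W(\rho)\sum_m\frac{\overline{a_\rho(m)}}{\sqrt m}V\Big(\frac m{T_2}\Big).
\end{equation}
Here, for any $\sigma>0$,
\begin{equation}\label{eq:V}
V(y)=\frac1{2\pi i}\int_{\Re s=\sigma}\frac{\Gamma(k/2+s)^2}{\Gamma(k/2)^2}(4\pi^2y)^{-s}\frac{ds}s .
\end{equation}
We have $V(y)=1+O(y^{1/2})$ and $V(y)\ll_A(1+y)^{-A}$ for every $A>0$.

Suppose that $\rho=\Ind_K^\QQ\psi$, and let $M_v$ be the restriction to $K_v$ of the local parameter of $f$. By inductivity,
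\begin{equation}\label{eq:induct}
\cL(s,\rho)=\prod_{v\nmid\infty}L(s,M_v\otimes\psi_v),\qquad W(\rho)=\prod_vW(M_v\otimes\psi_v).
\end{equation}
The local root numbers are taken with respect to the components $e_v$ of a fixed non-trivial character of $\mathbb A_K/K$.

\begin{proposition}\label{prop:Shimura}
Let $\sigma$ be an automorphism of $\CC$ fixing the coefficients of $f$. If $\cL(\frac12,\rho)=0$, then $\cL(\frac12,\rho^\sigma)=0$.
\end{proposition}

\begin{proof}
For a modular form $h$ of weight $l<k$, put $D(s,f,h)=\sum a_n(f)a_n(h)n^{-s}$. Shimura \cite[Theorem 3]{Shi} proved that, for an integer $m$ with $(k+l-2)/2<m<k$, the number $D(m,f,h)/(\pi^k\langle f,f\rangle)$ is algebraic and $\operatorname{Aut}(\CC)$-equivariant in $(f,h)$.

We take $l=1$ and $m=k/2$. Let $h$ be the form attached to $\rho$, with the coefficients of index not prime to $N=N_fN_\rho$ removed. Then $D(k/2,f,h)$ is the quotient of $\cL(\frac12,\rho)$ by $L(1,\chi)$, both taken without their Euler factors at $N$. Here $\chi$ is the product of the characters of the two forms. It is odd, so $L(1,\chi)$ is finite and non-zero. The omitted Euler factors are also finite and non-zero, and the result follows.
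\end{proof}

\section{Counting Artin representations}\label{sec:count}

In this section we show that the determinant of almost every $\rho\in\cR(X)$ has order close to $X$. We begin with the size of the family.

\subsection{A lower bound}

\begin{lemma}\label{lem:lower}
Let $M\ge1$. For large $X$, there are $\gg_MX^2$ representations $\rho\in\cR(X)$ with $(N_\rho,M)=1$.
\end{lemma}

\begin{proof}
Fix an imaginary quadratic field $K$ whose discriminant $D<-4$ is prime to $M$. Let $n>1$ be a squarefree product of split primes $\ell\nmid6M$, and let $\fq$ be an ideal of norm $n$. The group $(\cO_K/\fq)^\times=(\ZZ/n)^\times$ has $P=\prod_{\ell\mid n}(\ell-2)$ primitive characters. At least $(P-1)/2\geq P/3$ of them are even, and each even one extends to a Hecke character $\psi$ of conductor $\fq$. Since $\fq\ne\bar\fq$, the representation $\Ind\psi$ is irreducible. It is odd, and it determines $\psi$ up to conjugation.

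Each $\ell\mid n$ gives two choices for $\fq$. So it suffices to sum the coefficients of $\prod_\ell(1+2(\ell-2)\ell^{-s})$ up to $X/|D|$. This series is $\zeta_K(s-1)$ times an Euler product which converges absolutely for $\Re s>3/2$ and is positive at $s=2$. By the Wiener--Ikehara theorem, the sum is $\gg_MX^2$.
\end{proof}

\subsection{Exotic representations}

\begin{lemma}\label{lem:exotic}
Let $\rho$ be exotic and let $r$ be the conductor of $(\det\rho)^{60}$. Then $r^2\mid N_\rho$, and $[\QQ(\rho):\QQ]\le120N_\rho^{1/2}$.
\end{lemma}

\begin{proof}
The projective image has exponent dividing $60$. Hence every eigenvalue $\alpha$ of $\rho(g)$ satisfies $\alpha^{120}=\det\rho(g)^{60}$. If a ramification group fixes a non-zero vector, it follows that $(\det\rho)^{60}$ is trivial on it. Now \eqref{eq:cond} gives $2a_\ell((\det\rho)^{60})\le a_\ell(\rho)$, which is the first assertion. If $e\le r$ is the order of $(\det\rho)^{60}$, then all eigenvalues lie in $\mu_{120e}$. This gives the second.
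\end{proof}

\begin{proposition}\label{prop:exotic}
The number of exotic $\rho\in\cR(X)$ is $\lle X^{13/7}$.
\end{proposition}

\begin{proof}
Michel and Venkatesh \cite{MV} proved that the number of exotic weight one newforms of level $N$ and given character is $O_\eta(N^{6/7+\eta})$, uniformly in the character.

Let $r(N)^2$ be the largest square dividing $N$. There are $O_\eta(N^\eta)$ characters modulo $N$ of order dividing $60$. By Lemma \ref{lem:exotic}, only $O_\eta(r(N)N^\eta)$ characters can therefore occur as the determinant of an exotic representation of conductor $N$. Finally,
\[
\sum_{N\le X}r(N)\le\sum_{r\le X}r\cdot\frac X{r^2}\ll X\log X.\qedhere
\]
\end{proof}

\subsection{Dihedral representations}
Every ideal of $\cO_K$ can be written as $\fq=b\fq'$, where $b$ is a positive integer and $\ZZ\to\cO_K/\fq'$ is surjective. We call $b$ the \emph{content} of $\fq$, and of any character of conductor $\fq$.

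There are $O(X|D|^{-1}b^{-2}\log X)$ ideals of content $b$ and norm at most $X/|D|$. Each is the conductor of at most $4h_KX/|D|$ characters. Therefore
\begin{equation}\label{eq:trivialcount}
\#\{\psi\in\Psi_K(X)\text{ of content }b\}\ll X^2(\log X)^2|D|^{-3/2}b^{-2}.
\end{equation}

\begin{proposition}\label{prop:det}
The number of $\rho\in\cR(X)$ whose determinant has order at most $X^{99/100}$ is $O\big(X^2\exp(-(\log X)^{1/3})\big)$.
\end{proposition}

\begin{proof}
Put $B=\exp(3(\log X)^{1/3})$. By Proposition \ref{prop:exotic} and \eqref{eq:trivialcount}, we only need to count the $\rho=\Ind_K^\QQ\psi$ with $|D|\le B$ and content $b\le B$.

Fix $K$ and $\fq=b\fq'$. The determinant of $\rho$ determines $\psi$ on $\widehat\ZZ^\times$. This group maps onto $(\cO_K/\fq')^\times$, so its image in $(\cO_K/\fq)^\times$ has index at most $b^2$. Hence at most $4h_Kb^2\ll B^3$ characters of conductor $\fq$ give the same determinant. Let $s(N)$ be the number of characters modulo $N$ of order at most $X^{99/100}$. The number we have to bound is then
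\begin{equation}\label{eq:sN}
\ll B^4\sum_{N\le X}\tau(N)s(N).
\end{equation}

Let $\lambda(N)$ be the exponent of $(\ZZ/N)^\times$. The character group has a cyclic quotient of order $\lambda(N)$, in which at most $\tau(\lambda(N))X^{99/100}$ elements have order at most $X^{99/100}$. If $\lambda(N)>X^{199/200}$, it follows that $s(N)\lle X^{1-1/200}$. These $N$ contribute $\lle X^{2-1/200}$ to \eqref{eq:sN}.

Every other $N$ satisfies $N\le X^{399/400}$ or $\lambda(N)\le NX^{-1/400}$. By \cite[Theorem 5]{FPS}, for large $X$ and $\Delta\ge(\log\log X)^3$, we have
\[
\#\{N\le X:\lambda(N)\le Ne^{-\Delta}\}\le X\exp\big(-0.69(\Delta\log\Delta)^{1/3}\big).
\]
Take $\Delta=(\log X)/400$, and use $s(N)\le X$, the Cauchy--Schwarz inequality and $\sum_{N\le X}\tau(N)^2\ll X(\log X)^3$. The remaining contribution to \eqref{eq:sN} is
\[
\ll B^4X^2(\log X)^2\exp\big(-c_0(\log X\log\log X)^{1/3}\big)
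\]
for an absolute constant $c_0>0$. This is within the required bound.
\end{proof}

\section{Sums of Hecke characters}

We prove two estimates that are uniform in the quadratic field $K$. Both come from the following lemma.

\begin{lemma}\label{lem:smooth}
Let $\chi\neq1$ be a Hecke character of $K$ which is trivial at the infinite places. Let $\fm$ be a multiple of its conductor, with $|D|\Nm\fm\le Z$. If $\eta>0$ and $T\ge Z^{1+\eta}$, then for every $A>0$,
\[
\sum_{(\fn,\fm)=1}\chi(\fn)e^{-(\Nm\fn/T)^2}\ll_{\eta,A}Z^{-A}.
\]
\end{lemma}

\begin{proof}
Let $\ff$ be the conductor of $\chi$. The sum equals
\[
\frac1{4\pi i}\int_{\Re s=2}\Gamma(s/2)L(s,\chi)\prod_{\fp\mid\fm,\ \fp\nmid\ff}\big(1-\chi(\fp)\Nm\fp^{-s}\big)\,T^s\,ds.
\]
The gamma factor of $\chi$ is $\Gamma(s)$ or $\Gamma(s/2)^2$, up to exponentials. So $L(s,\chi)$ vanishes at $0,-2,-4,\dots$, and the integrand is entire.

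Move the line to $\Re s=-J$, where $J\geq1$. There the functional equation gives $L(s,\chi)\ll_J(|D|\Nm\ff)^{J+1/2}|s|^{2J+1}$, while the finite product is at most $(\Nm\fm/\Nm\ff)^{J+1}$. The integral is thus $O_J(Z^{J+1}T^{-J})=O_J(Z^{1-\eta J})$.
\end{proof}

For the trivial character we use the bound
\begin{equation}\label{eq:trivchar}
\sum_\fn e^{-(\Nm\fn/T)^2}\le\sum_m\tau(m)e^{-(m/T)^2}\ll T\log T\qquad(T\ge2).
\end{equation}

\begin{corollary}\label{cor:kernel}
Let $\chi$ be a Hecke character of order $m\geq1$ which is trivial at the infinite places, and let $\fm$ and $Z$ be as above. For all $T\geq1$ and $\eta>0$,
\[
\#\{\fn:\Nm\fn\le T,\ (\fn,\fm)=1,\ \chi(\fn)=1\}\ll_\eta(T+Z)^{1+\eta}/m.
\]
\end{corollary}

\begin{proof}
Put $T'=(T+Z)^{1+\eta/2}$. By positivity, the left-hand side is at most
\[
\frac em\sum_{j=0}^{m-1}\sum_{(\fn,\fm)=1}\chi^j(\fn)e^{-(\Nm\fn/T')^2}.
\]
Apply \eqref{eq:trivchar} for $j=0$ and Lemma \ref{lem:smooth} for $j\ne0$, noting that $m\ll Z$.
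\end{proof}

The next statement is a form of Huxley's large sieve \cite{Hux}, with a small loss that makes it uniform in $K$. We set $\psi(\fn)=0$ when $\fn$ is not prime to the conductor of $\psi$.

\begin{corollary}\label{cor:sieve}
For all $T\ge1$, $\eta>0$ and complex numbers $b(\fn)$,
\[
\sum_{\psi\in\Psi_K(X)}\Big|\sum_{\Nm\fn\le T}b(\fn)\psi(\fn)\Big|^2\ll_\eta\Big(T+\frac{X^2}{|D|}\Big)^{1+\eta}\sum_{\Nm\fn\le T}|b(\fn)|^2.
\]
\end{corollary}

\begin{proof}
We may assume that $|D|\le X$, and restrict to characters with given components at infinity. Put $Z=X^2/|D|\ge X$ and $T'=(T+Z)^{1+\eta/2}$. By duality and positivity, it suffices to bound the norm of the Hermitian matrix
\[
\Big(\sum_\fn\psi(\fn)\overline{\psi'(\fn)}e^{-(\Nm\fn/T')^2}\Big)_{\psi,\psi'}.
\]
Its diagonal entries are $O(T'\log T')$. Lemma \ref{lem:smooth}, with $\fm$ the product of the two conductors, shows that the other entries are $O_\eta(X^{-3})$. The matrix has $O(X^3)$ rows by \eqref{eq:trivialcount}, so the result follows.
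\end{proof}

\section{Non-vanishing for large character fields}

We now prove Theorems \ref{thmA} and \ref{thmB}. We may assume that $\varepsilon<1/4$. Let $\rho$ satisfy the hypothesis of Theorem \ref{thmA}, with $X=N_\rho$ large. By Lemma \ref{lem:exotic}, we have $\rho=\Ind_K^\QQ\psi$. Let $\fq$ be the conductor of $\psi$ and $d$ its order. Since $\QQ(\rho)\subset\QQ(\mu_d)$,
\begin{equation}\label{eq:d}
X^{3/4+\varepsilon}\le d\le4h_K\Nm\fq\ll X.
\end{equation}

\subsection{The Galois average}
For a finite place $v$ of $K$, fix a uniformizer $\varpi_v$. Let $\fp_v$ be the maximal ideal of $\cO_v$, $q_v$ its norm, $n_v$ the conductor exponent of $\psi_v$, and $\omega_v=\det M_v$.

By \cite[Proposition 3.8]{JL}, there is an integer $n_0$ with the following property. If $v\mid N_f$ and $\chi$ is a unitary character of $K_v^\times$ with conductor exponent $a(\chi)\ge n_0$, then
\begin{equation}\label{eq:stable}
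L(s,M_v\otimes\chi)=1,\quad a(M_v\otimes\chi)=2a(\chi),\quad W(M_v\otimes\chi)=W(\chi)W(\chi\omega_v).
\end{equation}
We also require $n_0\ge2a(\omega_v)+2$. Only finitely many local fields occur as $K_v$ with $v\mid N_f$, so $n_0$ can be chosen to depend only on $f$. If $v\nmid N_f$, then $M_v$ is unramified and \eqref{eq:stable} holds for every ramified $\chi$.

Let $S$ be the set of $v\mid N_f$ with $n_v<n_0$, and let $\fq_1$ be the part of $\fq$ prime to $S$. Choose an even integer $c$, depending only on $f$, such that:
\begin{itemize}
\item $c$ annihilates $(\cO_v/\fp_v^{n_0})^\times$ for all $v\mid N_f$;
\item $\QQ(\mu_c)$ contains the maximal abelian subfield of the coefficient field of $f$.
\end{itemize}
Then $\psi^c$ is trivial at infinity and has conductor dividing $\fq_1$. Put
\[
I=\{a\in(\ZZ/cd)^\times:a\equiv1\bmod c\},\qquad\rho_a=\Ind_K^\QQ\psi^a.
\]
For $a\in I$, the automorphism $\zeta\mapsto\zeta^a$ of $\QQ(\mu_{cd})$ extends to an automorphism of $\CC$ fixing the coefficients of $f$. By Proposition \ref{prop:Shimura}, it is enough to show that $\cL(\frac12,\rho_a)\ne0$ for one $a\in I$.

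For $\zeta\in\mu_d$, define $w(\zeta)=|I|^{-1}\sum_{a\in I}\zeta^a$.

\begin{lemma}\label{lem:average}
We have
\[
|w(\zeta)|\le\frac d{\varphi(d)}\sum_{t\mid d,\ \zeta^{ct}=1}\frac1t,\qquad\text{and hence}\qquad\sum_{\zeta\in\mu_d}|w(\zeta)|\lle1.
\]
\end{lemma}

\begin{proof}
Remove the condition $(a,d)=1$ by M\"obius inversion. For $t\mid d$, the classes $a$ modulo $cd$ with $a\equiv1\bmod c$ and $t\mid a$ form either the empty set or a progression of difference $ct$ and length $d/t$. The sum of $\zeta^a$ over such a progression is zero unless $\zeta^{ct}=1$. Since $|I|=\varphi(cd)/\varphi(c)\ge\varphi(d)$, the first bound follows. Summing it over $\zeta$ gives at most $c\,\tau(d)d/\varphi(d)$.
\end{proof}

\subsection{Dirichlet coefficients}
For an ideal $\fn$, let $\varpi_\fn$ be the finite id\`ele $(\varpi_v^{\ord_v\fn})_v$, and put $\psi[\fn]=\psi(\varpi_\fn)\in\mu_d$.

Let $a\in I$. If $v\mid\fq_1$, then \eqref{eq:stable} applies to $\psi_v^a$, whose conductor exponent is $n_v$. If $v\nmid\fq_1$, then $\psi_v^a$ is the product of $\psi_v$ and the unramified character $\psi_v^{a-1}$. It follows from \eqref{eq:induct} that $C=C(\rho_a)$ is independent of $a$, and that
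\begin{equation}\label{eq:series}
\cL(s,\rho_a)=\sum_{(\fn,\fq_1)=1}\lambda(\fn)\psi[\fn]^a\,\Nm\fn^{-s}
\end{equation}
for a multiplicative function $\lambda$ independent of $a$. Each local factor has at most two inverse roots, of absolute value at most one. So $\lambda(\fn)$ and its Dirichlet inverse $\lambda^*(\fn)$ are $O_\eta(\Nm\fn^\eta)$.

Put $\delta=\varepsilon/4$ and $r_0=\lceil1/(2\delta)\rceil$.

\begin{lemma}\label{lem:sparse}
For $X^\delta\le T\le X^{3/2}$, we have
\[
\sum_{\Nm\fn\le T,\ (\fn,\fq_1)=1}|w(\psi[\fn])|\lle T^{1/2}X^{-\varepsilon/r_0}.
\]
\end{lemma}

\begin{proof}
For $t\mid d$, let $R_t(T)$ be the number of ideals $\fn$ prime to $\fq_1$ with $\Nm\fn\le T$ and $\psi^{ct}(\fn)=1$. Let $r\geq1$ be minimal such that $T^r\ge X^{1/2}$. Then $r\le r_0$ and $T^r\le X^{3/2}$, so that
\[
T^r+X\le2T^{r/2}X^{3/4}.
\]
A product of $r$ ideals counted by $R_t(T)$ is counted by $R_t(T^r)$, and each ideal arises in this way $\lle1$ times. The order of $\psi^{ct}$ is at least $d/(ct)$. Corollary \ref{cor:kernel} with $Z=X$, together with \eqref{eq:d}, gives
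\[
R_t(T)^r\lle R_t(T^r)\lle\frac{t\,(T^r+X)}d\le2t\,T^{r/2}X^{-\varepsilon}.
\]
Thus $R_t(T)\lle t\,T^{1/2}X^{-\varepsilon/r_0}$. By Lemma \ref{lem:average}, the sum in the statement is $\lle\sum_{t\mid d}R_t(T)/t$, which completes the proof.
\end{proof}

\subsection{Root numbers}
For $v\mid\fq_1$, choose $\gamma_v\in K_v^\times$ such that $x\mapsto e_v(x/\gamma_v)$ has conductor exactly $\fp_v^{n_v}$. Put $G_v=(\cO_v/\fp_v^{n_v})^\times$ and
\[
\Kl_v(z)=\sum_{y\in G_v}\omega_v(y)^{-1}e_v\Big(\frac{y+z/y}{\gamma_v}\Big)\qquad(z\in G_v).
\]

\begin{lemma}\label{lem:Kl}
We have $|\Kl_v(z)|\le2q_v^{n_v/2}$ if $v\nmid2N_f$, and $\Kl_v(z)\ll q_v^{n_v/2}$ if $v\mid2N_f$.
\end{lemma}

\begin{proof}
This is the classical bound of Weil and Sali\'e. We recall the argument, dropping the subscript $v$. If $n=1$, then $\omega$ is unramified and the statement is Weil's bound.

Let $n\ge2$ and $m=\lfloor n/2\rfloor$. The character $\omega$ is trivial on $1+\fp^{n-m}$. For $t\in\fp^{n-m}$, replacing $y$ by $y(1+t)$ changes $y+z/y$ by $(y-z/y)t$ modulo $\fp^n$. Averaging over $t$, we see that only the $y$ with $y^2\equiv z\bmod\fp^m$ contribute. These lie in at most two classes modulo $\fp^m$, or eight if $v\mid2$. The trivial bound now suffices if $n$ is even or $v\mid2N_f$.

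In the remaining case $n=2m+1$, and each class contains some $y_0$ with $y_0^2=z$. For $y=y_0(1+t)$ with $t\in\fp^m$, we have $y+z/y\equiv2y_0+y_0t^2\bmod\fp^n$. The sum over $t$ is $q^m$ times a quadratic Gauss sum of absolute value $q^{1/2}$.
\end{proof}

\begin{proposition}\label{prop:root}
Uniformly in the id\`ele $x$, we have
\[
\frac1{|I|}\sum_{a\in I}W(\rho_a)\psi(x)^a\lle\frac{X^{1/2}}d.
\]
\end{proposition}

\begin{proof}
We use the formulae of \cite[\S3]{Tate}. If $\chi$ has conductor exponent $n_v\geq1$, then
\[
W(\chi)=\chi(\gamma_v)q_v^{-n_v/2}\sum_{y\in G_v}\chi(y)^{-1}e_v(y/\gamma_v).
\]
For $v\mid\fq_1$, equation \eqref{eq:stable} therefore gives
\[
W(M_v\otimes\psi_v^a)=\omega_v(\gamma_v)\psi_v(\gamma_v)^{2a}q_v^{-n_v}\sum_{z\in G_v}\psi_v(z)^{-a}\Kl_v(z).
\]
At any other finite place, the formula for unramified twists gives
\[
W(M_v\otimes\psi_v^a)=W(M_v\otimes\psi_v)\,\psi_v(\varpi_v)^{(a-1)m_v},
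\]
where the integer $m_v$ is independent of $a$ and is zero for almost all $v$. At the infinite places $\psi_v^a=\psi_v$, since $a$ is odd.

Put $G=\prod_{v\mid\fq_1}G_v$ and $\Kl=\prod_{v\mid\fq_1}\Kl_v$. Multiplying the local formulae, we find an id\`ele $x_0$ and a number $\kappa$ with $|\kappa|=1$, both independent of $a$, such that
\[
W(\rho_a)=\frac{\kappa\,\psi(x_0)^a}{\Nm\fq_1}\sum_{z\in G}\psi(z)^{-a}\Kl(z).
\]
Let $d_1$ be the order of $\psi|_G$. Each value of $\psi|_G$ is taken $|G|/d_1$ times. By Lemmas \ref{lem:average} and \ref{lem:Kl}, the average in the statement is
\[
\frac\kappa{\Nm\fq_1}\sum_{z\in G}w\big(\psi(xx_0)\psi(z)^{-1}\big)\Kl(z)\lle\frac{\Nm\fq_1^{1/2}}{d_1}.
\]
Finally, $\psi^{cd_1}$ is a character of the class group, so $d\le cd_1h_K$. Since $h_K\Nm\fq_1^{1/2}\lle X^{1/2}$, the result follows.
\end{proof}

\subsection{Proofs of Theorems \ref{thmA} and \ref{thmB}}

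\begin{proof}[Proof of Theorem \ref{thmA}]
All ideals in this proof are prime to $\fq_1$. Apply \eqref{eq:AFE} to $\rho_a$ with
\[
T_1=X^{3/2-2\delta},\qquad T_2=C/T_1\ll X^{1/2+2\delta}.
\]
Multiply by the mollifier
\[
P_a=\sum_{\Nm\fm\le X^\delta}\lambda^*(\fm)\psi[\fm]^a\,\Nm\fm^{-1/2}
\]
and average over $a\in I$. We write the result as $\Sigma_1+\Sigma_2$, according to the two sums in \eqref{eq:AFE}.

By \eqref{eq:series},
\[
\Sigma_1=\sum_\fl\frac{b(\fl)\,w(\psi[\fl])}{\Nm\fl^{1/2}},\qquad b(\fl)=\sum_{\fm\fn=\fl,\ \Nm\fm\le X^\delta}\lambda^*(\fm)\lambda(\fn)V\Big(\frac{\Nm\fn}{T_1}\Big).
\]
We split the sum into three ranges.
\begin{itemize}
\item In the range $\Nm\fl\le X^\delta$, replacing $V$ by $1$ costs $\lle X^\delta T_1^{-1/2}$ in total. After this replacement $b$ is the convolution of $\lambda^*$ and $\lambda$, so the range contributes $1+o(1)$.
\item In the range $X^\delta<\Nm\fl\le X^{3/2}$, we have $b(\fl)\lle1$. A dyadic decomposition and Lemma \ref{lem:sparse} show that the contribution is $\lle X^{-\varepsilon/r_0}$.
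\item In the range $\Nm\fl>X^{3/2}$, we have $b(\fl)\ll_A\Nm\fl\cdot(\Nm\fl/X^{3/2-\delta})^{-A}$ for every $A$. The contribution is $o(1)$.
\end{itemize}
Thus $\Sigma_1=1+o(1)$.

For $\Sigma_2$, we apply Proposition \ref{prop:root} with $x=\varpi_\fm\varpi_\fn^{-1}$. This gives
\[
\Sigma_2\lle\frac{X^{1/2}}d\sum_{\Nm\fm\le X^\delta}\frac{|\lambda^*(\fm)|}{\Nm\fm^{1/2}}\sum_\fn\frac{|\lambda(\fn)|}{\Nm\fn^{1/2}}\Big|V\Big(\frac{\Nm\fn}{T_2}\Big)\Big|\lle\frac{X^{3/4+3\delta/2}}d\le X^{-5\varepsilon/8}.
\]
The average of $P_a\,\cL(\frac12,\rho_a)$ is therefore $1+o(1)$ as $X\to\infty$, uniformly in $\rho$. For large $X$ some $\cL(\frac12,\rho_a)$ is non-zero, and hence so is $\cL(\frac12,\rho)$. Only finitely many $\rho$ have bounded conductor, so the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
The lower bound is Lemma \ref{lem:lower}. By Proposition \ref{prop:det}, we may assume that $\rho\in\cR(X)$ has determinant of order greater than $X^{99/100}$.

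Let $\theta$ have conductor $q\le X^{1/11}$, and put $\rho'=\rho\otimes\theta\in\cR$. By \eqref{eq:cond}, we have $N_{\rho'}\le N_\rho q^2\le X^{13/11}$. The order of $\det\rho'=\theta^2\det\rho$ is at least $X^{99/100-1/11}>X^{0.899}$. In particular $N_{\rho'}>X^{0.899}$. The values of $\det\rho'$ lie in $\QQ(\rho')$, so for large $X$,
\[
[\QQ(\rho'):\QQ]\ge X^{0.895}\ge N_{\rho'}^{0.755}.
\]
Theorem \ref{thmA} with $\varepsilon=1/200$ now applies to $\rho'$.
\end{proof}

\section{Non-vanishing in the cyclotomic tower}\label{sec:tower}

We turn to Theorem \ref{thmC}. We average over all characters of $\Gamma$ of one conductor. We cannot evaluate this average for an individual $\rho$, but the large sieve shows that it is rarely far from $1$.

\subsection{Two mean value estimates}

\begin{lemma}\label{lem:moments}
Let $j\in\{1,2\}$ and $1\le T\le X^3$. For all complex numbers $\beta(m)$,
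\[
\sum_{\psi\in\Psi_K(X)}\Big|\sum_{m\le T}\beta(m)a_{\Ind\psi}(m)\Big|^{2j}\lle\Big(T^j+\frac{X^2}{|D|}\Big)\Big(\sum_{m\le T}|\beta(m)|^2\Big)^j.
\]
\end{lemma}

\begin{proof}
Write $\prod_{v\nmid N_f\infty}L(s,M_v)=\sum\lambda_K(\fn)\Nm\fn^{-s}$. By \eqref{eq:induct}, the inner sum equals
\[
\sum_{\fn_0}c_\psi(\fn_0)\sum_{\Nm\fn\le T/\Nm\fn_0}\beta(\Nm\fn_0\fn)\lambda_K(\fn)\psi(\fn).
\]
Here $\fn_0$ runs through the ideals of norm at most $T$ supported above $N_f$, and $c_\psi(\fn_0)\lle1$. There are $\lle1$ such ideals, so by H\"older's inequality we may fix $\fn_0$.

The $j$-th power of the sum over $\fn$ has the form $\sum_{\Nm\fn\le T^j}b(\fn)\psi(\fn)$, with $b$ independent of $\psi$. The divisor bounds and the Cauchy--Schwarz inequality give $\sum|b(\fn)|^2\lle(\sum|\beta(m)|^2)^j$. Now apply Corollary \ref{cor:sieve}.
\end{proof}

\subsection{The cyclotomic average}
Let $q=p^n$ with $n\ge2$. The characters of $\Gamma$ of conductor $q$ are the Dirichlet characters modulo $q$ of order $p^{n-1}$. Let $\mathbb E$ denote the average over them, and let $g(\theta)$ be the Gauss sum of $\theta$. Put
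\[
u(m)=\mathbb E\,\theta(m),\qquad u^*(m)=\mathbb E\,\theta(m)g(\theta)^4q^{-2}.
\]

\begin{lemma}\label{lem:u}
We have $u(m)=0$ unless $m^{p-1}\equiv1\bmod q/p$. In particular, $u$ is supported on at most $p^2$ classes modulo $q$. Furthermore, $u^*(m)\ll q^{-1/2}$.
\end{lemma}

\begin{proof}
The sum of the conjugates of a $p$-power root of unity is zero unless its order divides $p$. This proves the assertions on $u$. Opening the Gauss sums gives
\[
u^*(m)=q^{-2}\sum_{z\in(\ZZ/q)^\times}u(mz)\sum_{x_1x_2x_3x_4\equiv z}e^{2\pi i(x_1+x_2+x_3+x_4)/q}.
\]
Put $l=\lfloor n/2\rfloor$. For $i\le3$, replace $(x_i,x_4)$ by $(x_i(1+t),x_4(1+t)^{-1})$ and average over $t\equiv0\bmod p^{n-l}$. This shows that only the terms with $x_1\equiv x_2\equiv x_3\equiv x_4\bmod p^l$ contribute to the inner sum. There are at most $4p^{3(n-l)}\ll q^{3/2}$ such terms, and at most $p^2$ values of $z$ occur.
\end{proof}

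\subsection{Proof of Theorem \ref{thmC}}
Fix a parity. Call $\rho\in\cR(X)$ \emph{bad} if $p\nmid N_\rho$ and $\cL(\frac12,\rho\otimes\theta)=0$ for every non-trivial character $\theta$ of $\Gamma$ whose conductor exponent has that parity. We have to show that the number of bad $\rho$ is $\lle X^{13/7}$.

Proposition \ref{prop:exotic} deals with the exotic representations. By \eqref{eq:trivialcount}, the fields with $|D|>X^{2/7}$ contribute $\lle X^{2-1/7}$ representations in total. So fix $K$ with $|D|\le X^{2/7}$. Choose $q=p^n$, with $n$ of the given parity, such that
\[
X^{1/4}|D|^{-3/8}\le q<p^2X^{1/4}|D|^{-3/8}.
\]
Then $q\ge X^{1/7}$.

Let $\rho=\Ind_K^\QQ\psi$ be bad and let $\theta$ have conductor $q$. Since $p\nmid N_fN_\rho$, the formulae for local constants give
\[
a_{\rho\otimes\theta}(m)=a_\rho(m)\theta(m),\qquad C(\rho\otimes\theta)=C(\rho)q^4,
\]
\[
W(\rho\otimes\theta)=\kappa_\rho\,\theta(C(\rho))\,g(\theta)^4q^{-2},
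\]
where $|\kappa_\rho|=1$ and $\kappa_\rho$ is the same for all such $\theta$. Apply \eqref{eq:AFE} to $\rho\otimes\theta$ with
\[
T_1=X^2/|D|,\qquad T_2=C(\rho)q^4/T_1\ll X|D|^{-1/2},
\]
and average over $\theta$.

In the first sum, the term $m=1$ is $1+o(1)$. By Lemma \ref{lem:u}, at most $p^2$ integers $1<m\le q$ contribute, and each of them exceeds $(q/p)^{1/(p-1)}$. Their total contribution is $o(1)$. Fix a small $\eta>0$ and truncate both sums using the decay of $V$. We obtain
\[
0=1+o(1)+S_1(\rho)+\kappa_\rho S_2(\rho),
\]
where
\begin{align*}
S_1(\rho)&=\sum_{q<m\le T_1X^\eta}\frac{a_\rho(m)u(m)}{\sqrt m}V\Big(\frac m{T_1}\Big),\\
S_2(\rho)&=\sum_{m\le T,\ p\nmid m}\frac{\overline{a_\rho(m)}\,u^*(C(\rho)\bar m)}{\sqrt m}V\Big(\frac m{T_2}\Big).
\end{align*}
Here $T=X^{1+\eta}|D|^{-1/2}$, and $\bar m$ is the inverse of $m$ modulo $q$. For large $X$, every bad $\rho$ therefore satisfies $|S_1(\rho)|\ge1/3$ or $|S_2(\rho)|\ge1/3$.

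The weights in $S_1$ are independent of $\rho$. They are supported on $O(1)$ classes modulo $q$ and on $m>q$, so the sum of their squares is $\lle1/q$. Lemma \ref{lem:moments} with $j=1$ gives
\[
\sum_{\psi}|S_1(\Ind\psi)|^2\ll_\eta\frac{X^{2+O(\eta)}}{|D|q},
\]
where $\psi$ runs through the elements of $\Psi_K(X)$ with bad induction.

The weights in $S_2$ depend on $\rho$ through $T_2$ and through the class of $C(\rho)$ modulo $q$. We remove the first dependence by inserting \eqref{eq:V} with $\sigma=\eta$, and the second by summing over all classes $y$. H\"older's inequality gives
\[
|S_2(\rho)|^4\ll_\eta X^{4\eta}\sum_{y\in(\ZZ/q)^\times}\int_{\mathbb R}\Big|\sum_{m\le T,\ p\nmid m}\frac{\overline{a_\rho(m)}\,u^*(y\bar m)}{m^{1/2+\eta+it}}\Big|^4e^{-|t|}\,dt.
\]
By Lemma \ref{lem:u}, the sum of the squares of the absolute values of the new weights is $\lle1/q$. Lemma \ref{lem:moments} with $j=2$ now gives
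\[
\sum_\psi|S_2(\Ind\psi)|^4\ll_\eta X^{O(\eta)}\cdot q\cdot\frac{X^2}{|D|}\cdot\frac1{q^2}=\frac{X^{2+O(\eta)}}{|D|q}.
\]

As $\eta$ is arbitrary, the number of bad $\rho$ induced from $K$ is
\[
\lle\frac{X^2}{|D|q}\le X^{7/4}|D|^{-5/8}.
\]
Summing over $|D|\le X^{2/7}$ gives $\lle X^{7/4+3/28}=X^{13/7}$, as required.\qed

\section{Applications to elliptic curves}

In this section, $f$ is the newform attached to $E$.

\subsection{Average ranks}
To average the rank, we need a crude bound for it on the exceptional set.

\begin{lemma}\label{lem:rank}
For every $\rho\in\cR$, both $r(E,\rho)$ and $\ord_{s=1}L(E,\rho,s)$ are $O_E((\log N_\rho)^2)$.
\end{lemma}

\begin{proof}
The order of vanishing is $O(\log(2C(\rho)))$ by the standard bound for the number of zeros in a unit interval \cite[Proposition 5.7]{IK}.

As $\rho$ is faithful on $\Gal(F/\QQ)$, formula \eqref{eq:cond} gives $a_\ell(V)\le a_\ell(\rho)\dim V$ for every representation $V$ of this group. By the conductor-discriminant formula, every subfield of $F$ has root discriminant at most $N_\rho$.

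There is a subfield $K\subset F$ of degree at most $60$ such that $\rho|_{G_K}$ contains a character $\psi$ of order $d\ll N_\rho$. In the dihedral case we take the quadratic field. In the exotic case we take the field cut out by the projective representation, over which $\psi^2=\det\rho$. Let $H/K$ be the cyclic extension cut out by $\psi$. Each of the $\varphi(d)$ conjugates of $\psi$ occurs in $E(H)\otimes\CC$ at least $r(E,\rho)$ times. Descent by $2$ over $H'=H(E[2])$ gives
\[
\varphi(d)\,r(E,\rho)\le\rank E(H')\ll_E[H':\QQ]+\log h_{H'}\ll_Ed\log N_\rho,
\]
since the root discriminant of $H'$ is $O_E(N_\rho)$. Finally, $d/\varphi(d)\ll\log N_\rho$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corD}]
By Theorem \ref{thm:BDR}, both ranks vanish outside the exceptional set of Theorem \ref{thmB}. By Lemma \ref{lem:rank}, the exceptional set contributes
\[
\ll_E X^2(\log X)^2\exp\big(-(\log X)^{1/3}\big)
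\]
to the sum. By Lemma \ref{lem:lower}, we have $\#\cR_E(X)\gg_EX^2$.
\end{proof}

\subsection{Selmer groups and Theta elements}

\begin{proof}[Proof of Corollary \ref{corE}]
Outside the exceptional set of Theorem \ref{thmC}, the hypothesis of Theorem \ref{thm:CL} holds with both parities of $m$. This gives the assertions on Fitting ideals, and the torsion property in the ordinary case. In that case the $\rho$-part of the Selmer group over $F\QQ_\infty$ has finite $\ZZ_p$-corank. It contains the $\rho$-part of $E(F\QQ_\infty)\otimes\QQ_p/\ZZ_p$, and $E(F\QQ_\infty)[p]=0$ by conditions (2) and (3). The multiplicities are therefore bounded. For the last assertion, apply Theorem \ref{thm:CL}(i) with $\theta=1$.
\end{proof}

\begin{remark}\label{rk:admissible}
Suppose that $p\geq5$ is a good prime for $E$ satisfying (3). We check that there are $\gg X^2/\log X$ admissible $\rho\in\cR(X)$.

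Fix an imaginary quadratic field $K$ in which $p$ is inert, with discriminant $D<-4$ prime to $2N_E$. Let $\ell\le X/|D|$ be a large split prime with $\ell\equiv-1\bmod4p$, and let $\fl$ be a prime above it. Every character of $(\cO_K/\fl)^\times/\{\pm1\}$ extends to a Hecke character $\psi$ of order prime to $2p$. At least half of them satisfy $\psi(p\cO_K)^{p-1}\neq1$.

For these, $\rho=\Ind\psi$ lies in $\cR(X)$, and $[F:\QQ]$ is twice an odd number prime to $p$. The eigenvalues of Frobenius at $p$ are $\pm\psi(p\cO_K)^{1/2}$. Their reductions are distinct and do not lie in $\mathbb F_p$. So $(E,\rho,p)$ is admissible, and summing over $\ell$ gives the claim.
\end{remark}

\end{document}
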